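# Invariance of plurigenera and stable limits for semistable smoothings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pluricanonical form on a projective simple normal crossing variety extends to one semistable smoothing if and only if it extends to every semistable smoothing. Hence the special fibre of a semistable degeneration determines the plurigenera of the general fibre and the stable limit.

## 1. Introduction

All varieties are defined over $\mathbb C$. We study the birational geometry of simple normal crossing (snc) varieties that occur as special fibres of degenerations.

**Definition 1.1** (Semistable smoothing, extendable form). Let $X$ be a connected projective snc variety of dimension $n$. A *semistable smoothing* of $X$ is a flat projective morphism $f\colon\mathcal X\to C$ from a smooth variety to a smooth affine curve, together with a point $0\in C$ and an isomorphism of schemes $f^{-1}(0)\simeq X$. We freely shrink $C$ around $0$. For a line bundle $L$ on $\mathcal X$, the space of *extendable forms* is
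$$V_m(\mathcal X,L)=\operatorname{Im}\bigl(H^0(\mathcal X,\omega_{\mathcal X/C}^{m}\otimes L)\to H^0(X,\omega_X^{m}\otimes L|_X)\bigr).$$
We put $V_m(\mathcal X)=V_m(\mathcal X,\mathcal O_{\mathcal X})$.

The dimension of $V_m(\mathcal X)$ is the $m$-th plurigenus of the general fibre. Our main result is the following.

**Theorem 1.2** (Independence of the smoothing). *Let $\mathcal X$ and $\mathcal X'$ be semistable smoothings of $X$. Let $L$ and $L'$ be relatively semiample line bundles on them, with an identification $L|_X\simeq L'|_X$. Then*
$$V_m(\mathcal X,L)=V_m(\mathcal X',L')\qquad\text{for every } m\ge1.$$
*In particular, the following hold.*

1. *The general fibres of $\mathcal X$ and $\mathcal X'$ have the same plurigenera, and hence the same Kodaira dimension and canonical volume.*
2. *The finitely generated subring $\bigoplus_{m\ge 0} V_m(\mathcal X)$ of the canonical ring of $X$ depends only on $X$.*
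3. *If the general fibres are of general type, then the two degenerations have the same stable limit in the sense of* [KSB], *namely $\operatorname{Proj}\bigoplus_m V_m(\mathcal X)$.*

The two smoothings may lie on different components of the deformation space of $X$.

**Remark 1.3.** In general $V_m(\mathcal X)$ is much smaller than $H^0(X,\omega_X^m)$. Let $\mathcal X$ be the blow-up of $S\times\mathbb A^1$ along $E\times\{0\}$, where $E$ is a smooth ample curve on a smooth surface $S$. Then $H^0(X,\omega_X^m)=H^0(S,mK_S+(m-1)E)$, whereas $V_m(\mathcal X)=H^0(S,mK_S)$.

**Remark 1.4** (Good minimal models). The last step of the proof uses the following statement for a general $\Delta\sim_{\mathbb Q}L/m$: if $K_{\mathcal X}+\Delta$ is pseudo-effective over $C$, then the klt pair $(\mathcal X,\Delta)$ has a good minimal model over $C$. It uses the same statement for $\mathcal X'$. This follows from [BCHM] when $L$ and $L'$ are ample, or when both general fibres are of general type. In the remaining cases it is the theorem of the recent preprints [Ope, Theorem 11.1] and [HJL, Theorem 1.1]. These preprints are used nowhere else.

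For smooth $X$ every pluricanonical form extends, by Siu's theorem [Siu]; see [LPWZ] for smooth Kähler families. For reducible $X$, Nakayama [Nak], assuming the minimal model conjectures, and Takayama [Tak] bounded the plurigenera of the general fibre from below by those of the components. Hacon and McKernan [HM] describe restricted algebras through fixed parts of linear systems on the total space. Karu [Kar] constructs simultaneous canonical models over a smooth base. To our knowledge, no earlier result compares the extendable forms of two unrelated smoothings of a reducible variety.

The theorem also bears on the minimal model program (MMP) for semi-log canonical varieties. Their canonical rings need not be finitely generated [Ko11], and their flips need not exist [AK19]. Ambro–Kollár [AK19] and Hashizume [Has] construct MMP steps when the modified locus contains no centre of negative discrepancy, and Hashizume deduces the existence of crepant semi-dlt models; see also [Lan]. A smoothing provides an MMP on $X$ without this restriction, in which strata and whole components may disappear. We show that the resulting models do not depend on the smoothing (Theorem 6.1).

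The difficulty is the following. The MMP of $\mathcal X$ produces new divisors $E$ in the smooth locus of the special fibre, and we must show that forms coming from $\mathcal X'$ have no pole along $E$. A disc transversal to $E$ degenerates on $\mathcal X$ to an arc with a tree of rational curves attached, which we call a tail. We show that the virtual number of such tails is positive on a resolution of $\mathcal X$. A pole along $E$ would force it to vanish on a resolution of $\mathcal X'$. These numbers are subject to wall-crossing, and the main point is that their simultaneous vanishing in the relevant range survives it.

Transporting rational curves by genus zero invariants is an idea of Kollár [Ko98] and Ruan [Rua]. We use the punctured maps of Abramovich, Chen, Gross and Siebert [ACGS2], with multiplicities as in [ACGS1]. Our tails are analogues of the broken lines of [GS]. We flatten evaluation maps as in [Ran], and we degenerate blow-ups as in [GPS].

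Section 2 recalls punctured maps, and Section 3 defines the virtual numbers of tails. Section 4 follows these numbers through degenerations. Theorem 1.2 is proved in Section 5, and Section 6 gives two consequences.

## 2. Definitions

Fibre products of log stacks are taken in the fine and saturated category, and Chow groups have rational coefficients. In this section and the next, $Y$ is a smooth projective variety with the log structure of an snc divisor $D=\sum D_i$. We put $K=K_Y+D$ and write $\Theta_Y$ for the log tangent bundle.

**Definition 2.1** (Cone complex, direction). Let $\Sigma(Y)$ be the cone complex of $(Y,D)$, with coordinates $x_i$, and let $\mathcal A$ be its Artin fan. A divisor $F=\sum c_iD_i$ defines the linear function $F(x)=\sum c_ix_i$. A *direction* is a nonzero integral vector $p=(p_i)$ tangent to a cone. We put
$$\Sigma_p=\{x\in\Sigma(Y)\mid x_i>0\text{ whenever }p_i\neq0\}.$$

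**Definition 2.2** (Tail). A *tail* of direction $p$ and class $\beta$ is a genus zero stable punctured map $u\colon R\to Y$ of class $\beta$ with a single puncture $o$, of contact order $-p$, together with a log section of $R$ supported at $o$.

Its tropicalization is a *tropical tail*. This is a metric tree mapping to $\Sigma(Y)$, with vertices labelled by curve classes. It has an initial segment of slope $p$ and length $\ell>0$, which runs from the *starting point*, given by the log section, to the *first vertex*. Edges are oriented away from the starting point. A tropical tail is *rigid* if no other tropical tail of the same combinatorial type has the same starting point.

Classes are taken in $H_2(Y,\mathbb Z)$, or in the homology of a closed subset containing all curves under consideration.

The subcurve of a vertex with $x_i>0$ maps into $D_i$. Let $R_0$ be a connected subcurve containing $o$, and let $q_j$ be the slopes of the edges leaving it. For $F$ supported on $D$ we have the balancing formula [ACGS2, Proposition 2.29]
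$$F\cdot R_0=\sum_jF(q_j)-F(p).\tag{2.1}$$

**Definition 2.3** (Weights). Let $\mathfrak M$ be a log algebraic stack of finite type whose reduction is, smooth locally, a union of orbit closures in a toric variety. A *stratum of rank $r$* is a component $S$ of the reduced locus where the characteristic monoid has rank $r$. It has a cone $\sigma_S$ of dimension $r$, with a lattice. We assume that $\dim S=k-r$ for a fixed $k$.

Let $\varepsilon\colon M\to\mathfrak M$ be a strict morphism from a proper Deligne–Mumford stack, with a perfect obstruction theory of rank $d-k$. We then call $M$ *virtually toroidal of dimension $d$*. The virtual pull-back $\varepsilon^![\bar S]$ of [Man] has dimension $d-r$. For $r=d$ we put $w(S)=\deg\varepsilon^![\bar S]$.

Let $h=(h_1,\dots,h_d)$ be global sections of the characteristic group of $\mathfrak M$. Let $z\in\mathbb R^d$ have $\mathbb Q$-linearly independent coordinates. We define the formal sum
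$$\nu_M(z)=\sum_{\operatorname{rank}S=d}w(S)\,\bigl|\det(h|_{\sigma_S})\bigr|\,\bigl[\text{the point of }\sigma_S\text{ where }h=z\bigr].$$
Cones without such a point are omitted. Only $d=1,2$ will occur.

**Remark 2.4.** The sum $\nu_M(z)$ is unchanged by *log alterations*, that is, by subdivisions and by root stacks along finite index sublattices. Indeed, virtual pull-back commutes with proper push-forward. A new stratum of rank $d$ lying over a stratum of larger rank has positive-dimensional fibres, so it has weight zero. A new stratum of rank $d$ lying over one of rank $d$ has degree $1/i$, where $i$ is the index of the new lattice, and the determinant is multiplied by $i$. Finally, $z$ lies on no rational wall.

We use the following results of [ACGS2, Theorems A–D, Theorem 3.25 and Remark 3.27]. They are summarized in [Gro, §2].

**Theorem 2.5** (Abramovich–Chen–Gross–Siebert). *Fix $p$ and $\beta$.*

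1. *Tails form a proper Deligne–Mumford log stack $T$. The log section gives an evaluation morphism $T\to Y$.*
2. *Let $\mathfrak T$ be the stack of the analogous prestable maps to $\mathcal A$, with components labelled by classes and with a lift of the evaluation to $Y$. The morphism $\varepsilon\colon T\to\mathfrak T$ is strict. It has a perfect obstruction theory dual to $R\pi_*u^*\Theta_Y(-o)$, of rank $-K\cdot\beta$.*
3. *Up to nilpotents, $\mathfrak T\to Y$ is idealized log smooth of relative dimension $-1$. The cone $\tau$ at a point parametrizes the tropical tails of that type. Near the point, $\mathfrak T$ is smooth over $Y\times_{\mathcal A}\mathcal B$. Here $\mathcal B$ is the union of the strata of the Artin cone of $\tau$ given by the faces in whose interior $\ell>0$ and the starting point lies in $\Sigma_p$.*
4. *The analogous statements hold with two punctures. Maps with a chosen node and a log section at that node form the fibre product over $Y$ of the stacks of their two halves. The same holds for maps to $\mathcal A$ with lifted evaluations, and the obstruction theories are compatible.*

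The stacks with log sections are those marked by a tilde in [ACGS2, §5]. In (3), the local ideal is generated by $\ell$ and by the coordinates of the starting point with $p_i\ne0$, since these are the generators of nonzero order at the puncture. We always replace $\mathfrak T$ by a quasi-compact open substack containing the image of $T$. Thus only finitely many types occur.

## 3. Virtual numbers of tails

Fix $p$ and $\beta$, put $e=-K\cdot\beta-1$, and assume $e\geq0$.

Subdivide the Artin fan of $\mathfrak T$ into a cone complex [ACMW] and apply combinatorial weak semistable reduction [AK00]. This gives log alterations $\mathfrak T'\to\mathfrak T$ and $Y'\to Y$, with $Y'$ a smooth stack, and a morphism $\mathfrak T'\to Y'$ whose local toric models are flat with reduced fibres.

Call a stratum $S\subset\mathfrak T'$ *principal* if $\sigma_S$ maps bijectively onto a cone $\sigma$ of $Y'$. The lattices then agree. By Theorem 2.5(3), $\bar S$ is flat with reduced fibres, of relative dimension $-1$, over the closed stratum $Y'_\sigma$.

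**Definition 3.1** (Virtual number of tails). Suppose $e=0$. For a principal stratum $S$, let $\deg S$ be the degree of the virtual pull-back of a fibre of $\bar S\to Y'_\sigma$. By conservation of number it does not depend on the fibre. For $x\in\Sigma_p$ in the interior of $\sigma$, put
$$\mu_x(p,\beta)=\sum_S\deg S\cdot[\Gamma_S(x)].$$
Here $S$ runs over the principal strata over $\sigma$, and $\Gamma_S(x)\in\sigma_S$ is the tropical tail starting at $x$. We regard $\mu_x$ as a finitely supported signed measure on tropical tails.

**Lemma 3.2.** *Let $N\to\mathfrak N$ be virtually toroidal of dimension $d-e$, with a morphism $\mathfrak N\to Y$ and with $d$ sections $h$ as in Definition 2.3. Put $M=N\times_YT$. Regard $\nu_M(z)$ as a sum of pairs, each consisting of a point $y$ of a cone of $\mathfrak N$ and a tropical tail. If $e>0$, then $\nu_M(z)=0$. If $e=0$ and $\nu_N(z)=\sum c_y[y]$, then*
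$$\nu_M(z)=\sum_y c_y\,[y]\otimes\mu_{x(y)},$$
*where $x(y)$ is the image of $y$ in $\Sigma(Y)$.*

*Proof.* By Remark 2.4 we may replace $Y$ and $\mathfrak T$ by $Y'$ and $\mathfrak T'$, and $N$ by its pull-back. Fibre products with $\mathfrak T$ over $Y$ are then ordinary fibre products.

Let $S$ be a stratum of $\mathfrak N\times_Y\mathfrak T$ occurring in $\nu_M(z)$. It lies over strata $S_1\subset\mathfrak N$ and $S_2\subset\mathfrak T$. Since the coordinates of $z$ are independent, $S_1$ has rank at least $d$. The map $\sigma_S\to\sigma_{S_1}$ is surjective and has the same fibre dimension as $\sigma_{S_2}\to\Sigma(Y)$. Hence $S_1$ has rank $d$, the stratum $S_2$ is principal, and $\sigma_S\to\sigma_{S_1}$ identifies the lattices.

Fix $S_1$ and $S_2$. The sum of the cycles $[\bar S]$ over them is the flat pull-back of $[\bar S_1]$ along $\bar S_2\to Y_\sigma$. Virtual pull-backs commute with flat pull-backs. So $\sum\varepsilon^![\bar S]$ is obtained from $\varepsilon^![\bar S_1]$ by this flat pull-back, followed by the virtual pull-back of $T\to\mathfrak T$.

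The class $\varepsilon^![\bar S_1]$ has dimension $-e$, so it vanishes if $e>0$. If $e=0$ it is a zero-cycle, and $\sum w(S)=w(S_1)\deg S_2$. ∎

Let $x$ be integral, and choose a morphism from the standard log point to $Y$ with tropical image $x$. Let $T_x\to\mathfrak T_x$ be the base change. Lemma 3.2, with $N$ the log point and $h$ its generator, gives
$$\mu_x=\nu_{T_x}(1).\tag{3.1}$$
The measure $\mu_x$ is homogeneous in $x$, and its atoms vary linearly on rational cones. So (3.1) shows that it does not depend on the alterations.

Let $q$ be a direction, $\gamma$ a class, $F$ a divisor supported on $D$ with $F(q)\neq0$, and $c$ an irrational number. A *cut* of a tropical tail $\Gamma$ is a point with $F=c$ on an edge of slope $q$, such that the part beyond the point has class $\gamma$. It divides $\Gamma$ into a *head* $\Gamma_0$ and a tropical tail $\Gamma_1$.

**Lemma 3.3.** *Suppose $K\cdot\beta=-1$.*

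1. *Every tropical tail in the support of $\mu_x$ is rigid, and its type is a contraction of the type of an actual tail.*
2. *Let $x_0\in\Sigma_p$. For all but finitely many $\theta>0$, the mass $\mu_x(\ell>\theta)$ is constant for $x$ near $x_0$.*
3. *Let $x$ be rational. Suppose that $\Gamma$ has an edge of nonzero slope beyond which the class $\gamma$ satisfies $K\cdot\gamma\le-2$. Then $\mu_x(\Gamma)=0$.*
4. *Let $x$ be rational, and fix $q,\gamma,F,c$ with $K\cdot\gamma=-1$. There are rational numbers $w(\Gamma_0)$ such that*
$$\sum_{\Gamma,\ \mathrm{cuts\ of}\ \Gamma}\mu_x(\Gamma)\,[\Gamma_0]\otimes[\Gamma_1]=\sum_{\Gamma_0}w(\Gamma_0)\,[\Gamma_0]\otimes\mu_{\operatorname{end}(\Gamma_0)}(q,\gamma).$$

*Proof.* (1) In (3.1) only strata of rank one occur, and their tropical tails are rigid. If such a stratum has nonzero weight, then its closure meets the image of $T_x$.

(2) Let $\sigma_0$ be the cone of $Y'$ containing $x_0$ in its interior, and let $\sigma$ be a cone having $\sigma_0$ as a face. For a principal stratum $S$ over $\sigma$, let $\ell_S$ be the value of $\ell$ at the point of $\sigma_S$ over $x_0$. Choose $\theta$ different from all these values.

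If $\ell_S>0$, Theorem 2.5(3) shows that $S$ lies in the closure of a unique principal stratum $S_0$ over $\sigma_0$. Compute $\deg S_0$ on the fibre over a point of the open stratum of $\sigma$. This fibre is reduced, and its generic points lie in principal strata. Hence $\deg S_0=\sum\deg S$, summed over the principal strata $S\subset\bar S_0$ over $\sigma$. Summing over the $S_0$ with $\ell_{S_0}>\theta$ gives (2).

(3), (4) By homogeneity we may assume that $x$ is integral. Let $M$ be the stack of tails in $T_x$ with a chosen node of slope $q$, with class $\gamma$ beyond the node, and with a log section at the node. It is virtually toroidal of dimension $2$. Let $h_1$ be the generator of the log point, and let $h_2$ be $F$ evaluated at the new section.

Apart from the smooth factor that lifts the new evaluation to $Y$, a rank two stratum for $M$ is an étale cover of a rank one stratum of $\mathfrak T_x$, given by the choice of an edge. Its cone has one more integral coordinate, namely the position on that edge. Therefore $\nu_M(1,c)$ is $|F(q)|$ times the left side of (4).

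By Theorem 2.5(4), $M=N\times_YT(q,\gamma)$, where $N$ is the proper stack of heads through the log point. Now (4) follows from Lemma 3.2. If $K\cdot\gamma\le-2$, the same lemma shows that the left side of (4) vanishes. Choosing $F$ and $c$ so that the given edge is cut proves (3). ∎

## 4. Tails in a degeneration

Let $\mathcal X,\mathcal X',L,L'$ be as in Theorem 1.2. We first modify the two smoothings in the same way near one component of $X$.

**Lemma 4.1.** *Let $V_0$ be a component of $X$, and let $E$ be a prime divisor over $V_0$. Let $\mathfrak a\subset\mathcal O_{\mathcal X}$ and $\mathfrak a'\subset\mathcal O_{\mathcal X'}$ be ideals that do not vanish identically on $V_0$. After finite base changes, there are smooth projective modifications $\mathcal Z$ and $\mathcal Z'$ of the two families, centred in the special fibres, with the following properties.*

1. *The special fibres $Z$ and $Z'$ have snc support. As log schemes over the standard log point, they are members of one projective log smooth family over a smooth connected variety $\Lambda$, compatibly with their maps to $X$.*
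2. *The strict transform $V$ of $V_0$ has multiplicity one. The other components that meet $V$ do so in irreducible divisors. Let $D_V$ be the sum of these divisors. Then $(V,D_V)\to V_0$ is constant in the family, and $E$ is a component of $D_V$.*
3. *Near $V$, the ideals $\mathfrak a\mathcal O_{\mathcal Z}$ and $\mathfrak a'\mathcal O_{\mathcal Z'}$ define divisors supported on the special fibres.*

*Proof.* Semistable log structures on $X$ correspond to trivializations of the line bundle $\mathcal Ext^1(\Omega_X,\mathcal O_X)$ on $\operatorname{Sing}X$; see [KN, §1] and [Ols, §3]. Two trivializations differ by a constant on each connected component of $\operatorname{Sing}X$. So the two log special fibres belong to a family over a torus $\Lambda$, with underlying scheme $X\times\Lambda$ and local models $x_0\cdots x_k=\lambda t$.

Over affine open sets, this family lifts to log smooth formal schemes over $\Lambda\times\operatorname{Spf}\mathbb C[[t]]$, uniquely up to isomorphism [Kat, 3.14]. We shall modify these local lifts. We replace $\Lambda$ by a finite étale cover when this is needed to remove monodromy of strata.

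We use the following *corner operation* of order $N$. Near $V_0=(x_0=0)$ write $t=x_0y$, where $y$ defines the rest of the fibre. Put $t=s^N$ and take the normalized blow-up of $(y,s)$. The strict transform of $V_0$ lies in the smooth chart
$$s=x_0'y,\qquad x_0=x_0'^{\,N}y^{N-1},\tag{4.1}$$
and it maps isomorphically onto $V_0$. Then take a projective toroidal resolution that is an isomorphism near it. This operation consists of base change and log blow-ups. So it is functorial for log schemes and commutes with reduction modulo $t$.

Choose a sequence of $k$ blow-ups $V\to V_0$, with smooth centres having normal crossings with the boundary, such that $E$ becomes a boundary component and $\mathfrak a\mathcal O_V$, $\mathfrak a'\mathcal O_V$ become monomial. Divisorial centres are allowed, and we end by blowing up each boundary component once. Now perform the following steps on the local lifts:

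- a corner operation of order $N\ge k+2$;
- the $k$ blow-ups of the total space with the chosen centres;
- a second corner operation, of large order.

Let $g$ be an automorphism of a local lift that is the identity on the log special fibre. We claim that it induces the identity on the log special fibre of the result. After the first step, $g\equiv\mathrm{id}\pmod{s^N}$. Suppose that $g\equiv\mathrm{id}\pmod{s^j}$ with $j\ge2$, and blow up an ideal $I\ni s$. On the chart where $a$ generates $I$, we have for $a'\in I$
$$g(a'/a)=\frac{a'/a+s^jc'/a}{1+s^jc/a}\equiv a'/a\pmod{s^{j-1}},$$
where $c,c'$ are regular. So $g\equiv\mathrm{id}\pmod{s^2}$ after the second step. Every local equation $x$ of a boundary component divides $s$, hence $g(x)/x\equiv1\pmod s$. Thus $g$ is the identity on the log special fibre. The third step preserves this, and the claim follows.

By the claim, the new log special fibres glue to a family over $\Lambda$. At the two given points of $\Lambda$ we recover the fibres obtained by applying the same steps to $\mathcal X$ and $\mathcal X'$. Each step has a relatively ample line bundle coming from the log structure, so the family is projective. This proves (1) and (2).

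After the second step, $\mathfrak a+(x_0)=(\text{a boundary monomial},x_0)$ near $V$. By (4.1), the third step makes $x_0$ divisible by $x_0'$ times this monomial. So the monomial generates $\mathfrak a$ near $V$. The same holds for $\mathfrak a'$, which proves (3). ∎

**Definition 4.2** (The numbers $N_b$). Compactify $\mathcal Z$ to a smooth projective variety. Remove from $\mathfrak a\mathcal O_{\mathcal Z}$ its divisorial part along $Z$. The remaining ideal is trivial near $V$. Let $W\to\mathcal Z$ principalize it by blowing up smooth centres in its cosupport that have normal crossings with the boundary. Divisorial centres are again allowed.

Blow up the same centres successively in the strict transforms of $\mathcal Z\times\{0\}\subset\mathcal Z\times\mathbb P^1$. We obtain a smooth projective variety $Y$. The reduced preimage $D$ of $Z\times\mathbb P^1\cup\mathcal Z\times\{0\}$ is snc, and $W$ and $V\times\mathbb P^1$ are components of it. The other components of $D$ cut out a divisor $D_W$ on $W$, and $K|_W=K_W+D_W$. Components of $D_W$ outside the special fibre are called *horizontal*.

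Let $t$ and $b$ be the linear functions on $\Sigma(Y)$ given by the pull-backs of $Z\times\mathbb P^1$ and $\mathcal Z\times\{0\}$. We work on the slice $t=1$. Let $v_b$ be the point with coordinate $1$ along $V\times\mathbb P^1$, coordinate $b\geq 0$ along $W$, and all other coordinates zero. A nonzero lattice point $p$ of the cone complex $\Sigma(V)$ of $(V,D_V)$ determines a direction at $v_b$ with $t(p)=b(p)=0$.

For $\beta\in H_2(X,\mathbb Z)$, consider the tails of direction $p$ that lie in fibres of $Y\to C\times\mathbb P^1$, have $K$-degree $-1$, and push forward to $\beta$. There is a relatively ample divisor on $Y$ that is the sum of a pull-back from $\mathcal X$ and a divisor supported on $D$. So these tails have bounded degree by (2.1). Let $\mu_x(p,\beta)$ be their measure, and put
$$N_b(p,\beta)=\text{the total mass of }\mu_{v_b+rp}(p,\beta)\quad\text{for }0<r\ll1.$$
By Definition 3.1, this is locally constant in $b$ outside a finite set of rational numbers. We define $Y'$, $W'$ and $N'_b$ from $\mathcal Z'$ and $\mathfrak a'$ in the same way.

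By balancing, $t$ and $b$ are constant on the tropicalization of each such tail.

**Lemma 4.3.** *We have $N_0(p,\beta)=N_0'(p,\beta)$.*

*Proof.* Use (3.1) with a log point $x$ of $Z\times\{1\}$. Near $\mathcal Z\times\{1\}$ we have $Y=\mathcal Z\times\mathbb P^1$. The factor $\mathbb P^1$ does not contribute, because $R\pi_*\mathcal O(-o)=0$.

Since $t$ has slope zero on every edge, the associated line bundle with section is pulled back from the base of any family of tails. Evaluating at $x$ shows that the section is zero. So all maps in question factor through $Z$, or through the closed substack $\mathcal A_0=(t=0)$ of the Artin fan. Hence $T_x\to\mathfrak T_x$ and its obstruction theory depend only on the smooth morphism $Z\to\mathcal A_0$.

The family in Lemma 4.1 is smooth over $\mathcal A_0\times\Lambda$, and $x$ extends to it étale locally on $\Lambda$. The stacks $T_x$ then form a proper family with a perfect obstruction theory relative to $\mathfrak T_x\times\Lambda$. The weights are constant by conservation of number. ∎

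Now fix $m\ge1$ and a nonzero section of $m(K_V+D_V)+L|_V$ whose divisor $mA$ is supported on $D_V$. By Lemma 4.1(2), we may regard $A$ as an effective $\mathbb Q$-divisor supported on $D$ and not containing $V\times\mathbb P^1$. We call $(p,\beta)$ *bad* if
$$A(p)+\tfrac1mL\cdot\beta<1.$$

**Lemma 4.4.** *Suppose that, for one $b\ge0$, we have $N_b(p,\beta)=0$ for all bad $(p,\beta)$. Then this holds for every $b\ge0$. The same is true for $N'_b$.*

*Proof.* The degree of a tail with respect to a suitable polarization of $\mathcal Z$ depends only on $(p,\beta)$. We use induction on this degree. Let $(p,\beta)$ be bad, and assume that $N_b$ vanishes identically for bad pairs of smaller degree. It suffices to show that $N_b(p,\beta)=N_{b_0}(p,\beta)$ for rational $b_0\ge0$ and rational $b$ close to $b_0$.

*Step 1: near and far vertices.* Let $\delta$ be $1$ minus the coordinate along $V\times\mathbb P^1$. On the slice $t=1$ it vanishes exactly at the points $v_b$. It has positive slope in every direction coming from $\Sigma(V)$.

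Take a tropical tail in the support of some $\mu_{v_b+rp}$ and prolong its initial segment back to $v_b$. By rigidity, the result is determined by its type and by $b$, and it depends affinely on $b$. So for $b\ne b_0$ close to $b_0$, it belongs to one of finitely many affine families $\Gamma(b)$, independent of $r$. Each family has a limit $\Gamma(b_0)$, in which some lengths may vanish.

Consider the finite set of pairs $(q,\gamma)$ consisting of $(p,\beta)$ and of the slopes and classes of those subtrees of the $\Gamma(b)$ whose slope comes from $\Sigma(V)$. Choose an irrational $c>0$ such that $4c$ is smaller than $1$ and than each of the following numbers:

- every positive value of $\delta$ at a vertex of a limit $\Gamma(b_0)$;
- the value of $\delta$ at the first vertex of every tail in the support of some $\mu_{v_{b_0}+rq}(q,\gamma)$.

There are finitely many values of the second kind, again by rigidity. For $b$ close to $b_0$, every vertex of $\Gamma(b)$ is either *near*, with $\delta<c$, or *far*, with $\delta>4c$.

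*Step 2: tails with far first vertex.* By Lemma 3.3(2) and the gap between $c$ and $4c$, the mass of the tails with far first vertex is locally constant on
$$\{v_b+rp\mid b\text{ close to }b_0,\ 0<\delta\le c\}.$$
Hence this mass equals $N_{b_0}(p,\beta)$.

Let $x_q$ be the point with $\delta=c$ on the ray from $v_{b_0}$ in direction $q$. Apply the same argument along this ray, and then apply Lemma 3.3(2) at $x_q$. We obtain a neighbourhood $U_q$ of $x_q$ and a length $\theta_q$, corresponding to a level of $\delta$ between $2c$ and $3c$, such that
$$\mu_x(q,\gamma)(\ell>\theta_q)=N_{b_0}(q,\gamma)\qquad\text{for }x\in U_q.\tag{4.2}$$

Fix $b$ close to $b_0$, and put $x=v_b+rp$ with $r$ small and rational. It remains to prove that the tails with near first vertex have total mass zero.

*Step 3: every such tail has a bad edge.* Let $\Gamma$ be in the support of $\mu_x$, with near first vertex. Let $R_0$ be the subcurve given by the largest connected set of near vertices that contains the first vertex. It maps into a fibre of $V\times\mathbb P^1\to\mathbb P^1$. Let $q_j$ be the slopes of the edges leaving $R_0$, and let $R_j$ be the subcurves beyond them, with classes $\gamma_j$ on $X$.

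In the limit $\Gamma(b_0)$, these edges start at $v_{b_0}$ and have positive length. So each $q_j$ comes from $\Sigma(V)$. For $b$ close enough to $b_0$, the edge crosses the level $\delta=c$ inside $U_{q_j}$.

On $V$ we have $K+L/m\equiv A$. Thus (2.1) gives
$$\sum_j\Bigl(A(q_j)+K\cdot R_j+\tfrac1mL\cdot\gamma_j\Bigr)=A(p)-1+\tfrac1mL\cdot\beta<0.$$
Here $A(q_j)\ge0$ and $L\cdot\gamma_j\ge0$. Also $K\cdot R_j\ge-1$, by Lemma 3.3(3). So there is a $j$ such that $K\cdot R_j=-1$ and $(q_j,\gamma_j)$ is bad. Call such an edge *bad*, and let $k(\Gamma)\ge1$ be the number of bad edges.

Each $R_j$ has smaller degree than the whole tail. Indeed, if there is another edge $i$ leaving $R_0$, then $R_i$ has nonzero intersection with $V\times\mathbb P^1$ by (2.1), so it is not contracted in $\mathcal Z$. If there is no other edge, then $R_0$ is not contracted, by stability. By induction, $N_{b_0}(q_j,\gamma_j)=0$ for every bad edge.

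*Step 4: cancellation.* The mass to be computed is
$$\sum_{\Gamma}\ \sum_{\text{bad edges of }\Gamma}\frac{\mu_x(\Gamma)}{k(\Gamma)}.$$
Cut each bad edge at $\delta=c$, and group the terms by $(q,\gamma)$ and by the head $\Gamma_0$. These data determine $k(\Gamma)$.

Consider any tail in the support of $\mu_x$ that has a cut with these data. Its cut edge is bad, and the next vertex is far, so the part beyond the cut has $\ell>\theta_q$. By Lemma 3.3(4) and (4.2), the group therefore contributes
$$\frac{w(\Gamma_0)}{k(\Gamma)}\,\mu_{\operatorname{end}(\Gamma_0)}(q,\gamma)(\ell>\theta_q)=\frac{w(\Gamma_0)}{k(\Gamma)}\,N_{b_0}(q,\gamma)=0.$$
The proof for $N'_b$ is identical. ∎

**Lemma 4.5.** *Let $M$ be a relatively nef $\mathbb Q$-divisor on $\mathcal X$. Suppose that*
$$K_W+D_W+M\equiv P+\Xi$$
*on the special fibre of $W$, where $P$ is nef and $\Xi$ is supported on $D_W$. Fix $(p,\beta)$, and let $b$ be a large integer and $r>0$ a small rational number. Then every tail in the support of $\mu_{v_b+rp}(p,\beta)$ has a connected subcurve $R_0\ni o$ with the following properties.*

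1. *The vertices of $R_0$ have positive coordinate along $W$.*
2. *The slope $q_j$ of an edge leaving $R_0$ has nonnegative coordinates along $D_W$. These coordinates are not all zero, and they vanish along the components in the special fibre.*
3. *We have*
$$P\cdot R_0+\sum_j\bigl(\Xi(q_j)-1\bigr)\le \Xi(p)-1+M\cdot\beta.\tag{4.3}$$

*The same holds for $W'$.*

*Proof.* As in Step 1 above, for large $b$ the tail belongs to one of finitely many affine families. Write the position of a vertex as $y_0+by_1$. Then $y_1$ has nonnegative coordinates, $t(y_1)=0$ and $b(y_1)=1$.

Let $e_W$ generate the ray of $W$. The first vertex has $y_1=e_W$. Let $R_0$ be given by the largest connected set of vertices with $y_1=e_W$ that contains the first vertex. The slope of an edge leaving $R_0$ is a positive multiple of $y_1-e_W\neq0$, where $y_1$ belongs to its other end. This proves (1) and (2).

By Lemma 3.3(3), the subcurves beyond these edges satisfy $(K+M)\cdot R_j\ge-1$. By (2.1),
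$$-1+M\cdot\beta=P\cdot R_0+\sum_j\Xi(q_j)-\Xi(p)+\sum_j(K+M)\cdot R_j.$$
This gives (4.3). ∎

## 5. Proof of main result

**Proposition 5.1.** *Let $\phi\colon\mathcal X\dashrightarrow\mathcal X_+$ be a birational contraction over $C$ that is the ample model of $K_{\mathcal X}+M$, where $M$ is a relatively nef $\mathbb Q$-divisor. Let $E$ be a prime divisor on the special fibre $X_+$ at whose generic point $\mathcal X_+\to C$ is smooth. Then every $\sigma\in V_m(\mathcal X',L')$, regarded as a rational section of $(mK_{\mathcal X_+/C}+\phi_*L)|_{X_+}$, has no pole along $E$.*

*Proof.* Let $V_0$ be the component of $X$ whose transform contains $E$. We may assume that $\sigma|_{V_0}\ne0$. Let $s'$ be an extension of $\sigma$ to $\mathcal X'$, and let $\mathfrak a'$ be the ideal of its zero divisor. Let $\mathfrak a$ be the base ideal of $|k(K_{\mathcal X}+M)|$ for sufficiently divisible $k$.

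Apply Section 4 to these data. We use the pull-back of $\sigma$ to $V$ to define $A$ and the bad pairs. Its divisor is supported on $D_V$ by Lemma 4.1(3).

*Step 1: the numbers vanish for bad pairs.* The pull-back of $s'$ is a section of $m(K_{W'}+D_{W'})+L'$. Its divisor $m\Xi'$ is supported on $D_{W'}$, and $\Xi'(p)=A(p)$. Horizontal components have coefficient at least $1$ in $\Xi'$, because $s'$ is a regular pluricanonical form on the general fibre.

Apply Lemma 4.5 to $W'$, with $L'/m$ in place of $M$ and with $P=0$. The left side of (4.3) is nonnegative, and the right side is negative when $(p,\beta)$ is bad. So for each bad pair, $N'_b(p,\beta)=0$ for large $b$.

The proof of Lemma 4.4 shows that $N'_b(p,\beta)$ is constant in $b$ once the numbers vanish for bad pairs of smaller degree. By induction, $N'_0$ therefore vanishes on all bad pairs. Lemmas 4.3 and 4.4 now give
$$N_b(p,\beta)=0\quad\text{for all bad }(p,\beta)\text{ and all }b\ge0.\tag{5.1}$$

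*Step 2: the tail attached to $E$.* The map $g\colon W\to\mathcal X_+$ is a morphism near the special fibre. We have $K_W+D_W+M\equiv P+\Xi$, where $P$ is the pull-back of a relatively ample divisor and $\Xi$ is supported on $D_W$. Every horizontal component lies over the base locus. So it has coefficient greater than $1$ in $\Xi$, and its image in $\mathcal X_+$ has codimension at least two. In particular, this image does not contain $E$.

Choose functions $z=(z_1,\dots,z_{n-1})$ on $\mathcal X_+$ that are étale coordinates on an open subset of $E$, and then choose a general point $e\in E$. Near $g^{-1}(e)$, let $\mathcal S\subset W$ be the fibre of $z\circ g$ over $z(e)$. By generic smoothness, $\mathcal S$ is a smooth surface transversal to the strata of $D_W$. It meets no horizontal component. It is a modification at $e$ of the smooth surface $z=z(e)$ in the base change of $\mathcal X_+$.

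Make a base change of sufficiently divisible degree and normalize. We get a finite log étale morphism $\tilde{\mathcal S}\to\mathcal S$ whose source has reduced nodal special fibre. This fibre consists of an arc in $V$ transversal to $E$, and of a tree $R_E$ of rational curves over $e$ that meets the arc in one point.

By construction, $Y$ contains the total space of a line bundle $\mathcal O_W(-F)$ as an open neighbourhood of $W$. Here $F$ is effective and supported on $D_W$, and the map to $\mathbb P^1$ is induced by $\mathcal O_W(-F)\subset\mathcal O_W$. For a large integer $b$, the function $t^b$ on $\tilde{\mathcal S}$ is a section of this bundle that vanishes on the special fibre. It defines a log morphism $\tilde{\mathcal S}\to Y$.

Restrict this morphism to $R_E$ and choose a log section at the node. We obtain a tail starting at $x=v_b+rp$ for any small rational $r>0$, where $p$ generates the ray of $E$ in $\Sigma(V)$. Its $K$-degree is $\deg\omega_{R_E}(o)=-1$. Let $\beta$ be its class on $X$. Since $P\cdot R_E=0$, formula (2.1) gives
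$$\Xi(p)-1+M\cdot\beta=0.\tag{5.2}$$

*Step 3: $N_b(p,\beta)>0$ for large $b$.* Compute $\mu_x$ by (3.1), using the log point given by $R_E$. In Lemma 4.5 we have $\Xi(q_j)>1$ for every $j$. By (4.3) and (5.2), there are therefore no edges leaving $R_0$. So only tropical tails all of whose vertices have positive coordinate along $W$ contribute.

The closures of the corresponding strata parametrize tails $u\colon R\to W$. These have $P$-degree zero by (2.1) and (5.2), so they map into $g^{-1}(e)$. We show that each such tail contributes positively.

Let $y$ be the coordinate on $\mathbb P^1$. Along $g^{-1}(e)$, the forms $dz_i$, $d\log t$ and $d\log y$ define a surjection $\Theta_Y\to\mathcal O^{n+1}$. Its kernel $\Theta_1$ is a line bundle isomorphic to $\mathcal O(-K)$. The log differential of $u$ takes values in $\Theta_1$. It is thus a section of $u^*\Theta_1\otimes\omega_R(o)$, which has total degree zero.

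On a component where this section is nonzero, the degree is nonnegative. On a component where it vanishes, $u$ is constant, and the degree is positive by stability. Hence the section vanishes nowhere, and the log normal bundle of $u$ is $\mathcal O_R^{n+1}$.

Infinitesimal automorphisms, deformations and obstructions of the tail over the log point are governed by the complex $\Theta_R(-o)\to u^*\Theta_Y(-o)$. Its hypercohomology is $H^*(R,\mathcal O_R(-o))^{n+1}=0$. So $T_x$ is idealized log étale over the log point at $u$.

If $u$ lies in a stratum $S$ of rank $\rho$, it follows that $\varepsilon^{-1}(S)$ is étale over $B\mathbb G_m^{\rho-1}$ near $u$. As $T_x$ is Deligne–Mumford, we get $\rho=1$. Thus $u$ is an isolated unobstructed point of $\varepsilon^{-1}(\bar S)$, and it contributes $1/|\operatorname{Aut}u|$ to $w(S)$. Since $R_E$ is such a tail, $N_b(p,\beta)>0$.

*Step 4: conclusion.* By (5.1), the pair $(p,\beta)$ is not bad. Let $\tau$ be a generator of $mK_{\mathcal X_+/C}+\phi_*L$ near $e$. Near $g^{-1}(e)$ it is a rational section of $m(K_W+D_W)+L$. Its divisor $G$ is supported on the special fibre and does not contain $V$. By (2.1),
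$$-m+L\cdot\beta=G\cdot R_E=-G(p).$$
Therefore
$$\operatorname{ord}_E(\sigma/\tau)=mA(p)-G(p)=mA(p)+L\cdot\beta-m\ge0.\qquad∎$$

*Proof of Theorem 1.2.* By symmetry, it is enough to show that every $\sigma\in V_m(\mathcal X',L')$ extends to $\mathcal X$. Choose a general $\Delta\sim_{\mathbb Q}L/m$ with $\lfloor\Delta\rfloor=0$ such that $(\mathcal X,X+\Delta)$ is snc.

Run a $(K_{\mathcal X}+\Delta)$-MMP over $C$ with scaling of an ample $\mathbb R$-divisor $H$ whose coordinates in $N^1(\mathcal X/C)$ are linearly independent over $\mathbb Q$:
$$\mathcal X=\mathcal X_0\dashrightarrow\mathcal X_1\dashrightarrow\cdots\dashrightarrow\mathcal X_l.$$
By [BCHM], Remark 1.4 and [Bir, Theorem 4.1], it ends with a Mori fibre space or a good minimal model. It is also a $(K_{\mathcal X}+X+\Delta)$-MMP. So each $(\mathcal X_i,X_i+\Delta_i)$ is $\mathbb Q$-factorial and dlt, where $X_i$ is the special fibre.

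Each $\mathcal X_i$ satisfies the hypothesis of Proposition 5.1. Indeed, by the choice of $H$, at most one rational line of curve classes is annihilated by $K_{\mathcal X_{i-1}}+\Delta_{i-1}+\lambda H_{i-1}$ for a given $\lambda>0$. So at the scaling number this semiample divisor defines exactly the extremal contraction. For slightly smaller $\lambda$, its transform on $\mathcal X_i$ is ample, and all previous steps are negative for it. Both conditions are open, so we can perturb $\Delta+\lambda H$ to an ample $\mathbb Q$-divisor $M$.

Let $L_i$ be the transform of $L$, and put $\mathcal F_i=\mathcal O_{\mathcal X_i}(mK_{\mathcal X_i/C}+L_i)$. This sheaf is Cohen–Macaulay [KM, Corollary 5.25], and hence so is $\mathcal F_i|_{X_i}$. We check that $\sigma$ is regular at each codimension one point of $X_i$.

- If the point lies on a single component, then it is a smooth point, because the components are normal. Proposition 5.1 applies.
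- Otherwise it is the generic point of an lc centre, and $\mathcal X_i\dashrightarrow\mathcal X$ is an isomorphism there [KM, Lemma 3.38].

So $\sigma$ defines a section $\sigma_i\in H^0(X_i,\mathcal F_i|_{X_i})$.

A component of $X_i$ contracted by the next step is covered by $(K_{\mathcal X_i}+\Delta_i)$-negative curves, so $\sigma_i$ vanishes on it. Thus $\sigma$ vanishes on all components contracted by the MMP. If $\mathcal X_l$ is a Mori fibre space, the same argument gives $\sigma=0$.

Suppose that $\mathcal X_l$ is a good minimal model. The pair $(\mathcal X_l,\Delta_l)$ is klt, and
$$mK_{\mathcal X_l}+L_l-(K_{\mathcal X_l}+\Delta_l)\sim_{\mathbb Q}(m-1)(K_{\mathcal X_l}+\Delta_l)$$
is semiample over $C$. Hence $H^1(\mathcal X_l,\mathcal F_l)$ is torsion-free over $C$. This is Kollár's torsion-freeness theorem [Fuj, Theorem 6.3], applied on a log resolution together with relative Kawamata–Viehweg vanishing. So $\sigma_l$ lifts to a section of $\mathcal F_l$.

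The corresponding section on $\mathcal X$ agrees with $\sigma$ on the surviving components. It vanishes on the contracted components, because the MMP is $(K_{\mathcal X}+\Delta)$-negative. It therefore extends $\sigma$.

Statement (1) follows by taking dimensions. The ring $\bigoplus V_m(\mathcal X)$ is the special fibre of the relative canonical algebra, which is finitely generated by [BCHM]. This gives (2). In the general type case its $\operatorname{Proj}$ is the special fibre of the relative canonical model, which gives (3). ∎

## 6. Properties of extendable forms

We first record the consequence for the MMP with scaling. It uses only the case of Remark 1.4 covered by [BCHM].

**Theorem 6.1.** *Let $H$ be an ample line bundle on $X$ that extends to two semistable smoothings $\mathcal X$ and $\mathcal X'$, and let $\lambda>0$ be rational. Then $K_{\mathcal X}+\lambda H$ is relatively pseudo-effective if and only if $K_{\mathcal X'}+\lambda H$ is. In that case the special fibres of their ample models are isomorphic, compatibly with the rational maps from the components of $X$.*

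*Proof.* By Theorem 1.2, the graded subrings $\bigoplus_mV_m(\mathcal X,H^{m\lambda})$ and $\bigoplus_mV_m(\mathcal X',H^{m\lambda})$, with $m\lambda\in\mathbb Z$, coincide. By [BCHM], they are nonzero in positive degree exactly in the pseudo-effective case. In that case their $\operatorname{Proj}$ is the special fibre of the ample model. ∎

The next theorem extends Siu's theorem to families whose base may be reducible, with components that meet only along singular fibres.

**Theorem 6.2.** *Let $B$ be a connected reduced seminormal scheme of finite type, with the log structure defined by a non-zero-divisor $\psi\in\mathcal O(B)$. Let $f\colon\mathcal Y\to B$ be a projective log smooth morphism with connected snc fibres and with étale local charts $x_0\cdots x_k=\psi$. Then $f_*\omega^m_{\mathcal Y/B}$ is locally free for every $m\ge1$. In particular, all fibres over $B^\circ=(\psi\ne0)$ have the same plurigenera.*

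*Proof.* Let $s\in B\setminus B^\circ$. Consider a smooth pointed curve $(C,0)\to(B,s)$ that meets $B^\circ$. We claim that the space $V_s\subset H^0(\mathcal Y_s,\omega^m_{\mathcal Y_s})$ of forms extending over $C$ does not depend on the curve.

This space is unchanged by finite base change. So for two such curves we may assume that $\psi$ pulls back to the same sufficiently divisible power of a local parameter. The two log special fibres are then isomorphic. By [KKMS], one projective subdivision turns both families into semistable smoothings of the same variety $\tilde X$, with the same map $\tilde X\to\mathcal Y_s$. These resolutions are crepant, and pull-back of forms to $\tilde X$ is injective. The claim follows from Theorem 1.2.

Locally on $B$, choose a sufficiently ample effective Cartier divisor $H$ that is flat over $B$. Then $\mathcal E=f_*\omega^m_{\mathcal Y/B}(H)$ is locally free and commutes with base change. Over $B^\circ$, the sheaf $f_*\omega_{\mathcal Y/B}^m$ is a subbundle of $\mathcal E$, by [Siu] and Grauert's theorem.

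Let $B'$ be the closure of the resulting section in the union of the Grassmann bundles of $\mathcal E$. Every point of $B'$ over $s$ is a limit along a curve as above, so it equals $V_s$. Thus $B'\to B$ is proper and bijective. It is an isomorphism because $B$ is seminormal.

We obtain a subbundle $\mathcal V\subset\mathcal E$ over $B$. Both $\mathcal V$ and $f_*\omega_{\mathcal Y/B}^m$ consist of the sections of $\mathcal E$ whose restriction to $B^\circ$ lies in $f_*\omega_{\mathcal Y/B}^m$. So they are equal. ∎
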